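\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{para}[theorem]{}

\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\Root}{Root}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\rk}{rk}
\newcommand{\PP}{\mathbf P}
\newcommand{\Pd}{\check{\mathbf P}}
\newcommand{\ZZ}{\mathbf Z}
\newcommand{\QQ}{\mathbf Q}
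\newcommand{\Gm}{\mathbf G_m}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cZ}{\mathcal Z}

\begin{document}

\title[Lefschetz theorems for the Picard group]{Lefschetz theorems for the Picard group\\ in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a normal quasi-projective variety over an algebraically closed field of characteristic $p$. We prove that, for all hyperplanes $H$ in a dense Zariski open set, the map $\Cl(X)\to\Cl(X\cap H)$ is bijective if $\dim X\ge4$, and is injective with free cokernel of finite rank if $\dim X=3$. No vanishing hypothesis is made and $p$ is not inverted. The key is a Lefschetz theorem for logarithmic differential forms. We also show that the statement fails for special smooth hyperplane sections of smooth projective varieties: in every dimension $\ge4$, the kernel and the cokernel can be cyclic of any order $p^e$.
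\end{abstract}

\maketitle

\section*{Introduction}

Let $X$ be a smooth projective variety of dimension $\ge 4$, and $Y$ a smooth hyperplane section. Grothendieck proved that $\Pic(X)\to\Pic(Y)$ is bijective provided that $H^i(Y,\cO_Y(-m))=0$ for $i=1,2$ and all $m>0$ \cite[XII 3.6]{SGA2}. In characteristic zero this hypothesis follows from Kodaira's theorem. In characteristic $p$ his method compares $X$ only with a large infinitesimal neighbourhood of $Y$, and he asked whether that neighbourhood can be replaced by $Y$ itself \cite[XII 4.10]{SGA2}.

We answer this question for Picard groups. \emph{The answer is yes for a general hyperplane}, that is, for all hyperplanes in a dense Zariski open set. For this, $X$ need not be projective (Theorem \ref{main}), and it need only be normal if Picard groups are replaced by divisor class groups (Corollary \ref{class}). When $\dim X=3$, restriction is injective with free cokernel of finite rank. \emph{The answer is no for an arbitrary smooth hyperplane section}: the kernel and the cokernel can be cyclic of any order $p^e$ (Theorem \ref{example}).

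The following was known. Weil proved injectivity for the generic section \cite{We}. For smooth projective $X$, Grothendieck's method gives the theorem up to $p$-primary torsion. Ravindra and Srinivas treated class groups of normal projective varieties in characteristic zero \cite{RS}. The closest work in characteristic $p$ is that of Ji \cite[Theorem 1.1]{Ji}, on sections of a normal projective variety by hypersurfaces of degree $d\ge2$. She proves injectivity for a general section. When $\dim X\ge4$, she proves surjectivity for a \emph{very general} section: up to $p$-primary torsion if the ground field is not $\overline{\mathbf F}_p$, and exactly if it has infinite transcendence degree. For threefolds she obtains a Noether--Lefschetz theorem up to torsion. Our theorem holds on a Zariski open set, and hence also over $\overline{\mathbf F}_p$. It allows $d=1$ and non-projective $X$, and it excludes torsion in the cokernel for threefolds. For sufficiently ample divisors on smooth projective varieties, Lefschetz theorems in flat cohomology are proved in \cite{CZ}.

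We now describe the contents. Section 1 contains the central result (Theorem \ref{forms}). A logarithmic form of small degree on the geometric generic hyperplane section comes from $X$, as soon as it has no pole along any divisor dominating $X$. We do not use the formal completion along $Y$. We fix a point of $X$ and move the hyperplane through it. A logarithmic form acquires no poles during this motion, and this forces it to be constant. Studying a base change of the universal section through its projection to $X$ is an idea familiar from Nori's connectivity theorem \cite{No}. As in Bhatt and de Jong \cite{BdJ}, the substitute for Kodaira's theorem is the vanishing theorem of Hochster and Huneke.

In Section 2 we deduce that a line bundle has the same roots on $X$ as on the geometric generic section. Section 3 passes to general sections, and obtains injectivity and the freeness of the cokernel. Section 4 proves surjectivity, using resolution of threefolds and Ambrosi's specialization theorem; the latter also enters in \cite{Ji}. Section 5 gives applications to factorial rings, to the Noether--Lefschetz problem and to the Brauer group. Section 6 contains the counterexamples, and Section 7 the questions that we leave open.

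\smallskip
\emph{Conventions.} The field $k$ is algebraically closed of characteristic $p>0$, and $\ell$ denotes a prime $\ne p$. A variety is an integral separated scheme of finite type over a field, which is $k$ unless otherwise stated. We write $\Pd$ for the dual of $\PP^N$. A linear section of $X$, relative to a morphism $f\colon X\to\PP^N$, is the inverse image of a linear subspace. We use Bertini's theorem in the form \cite[6.3]{Jo}: general and geometric generic sections of codimension $c$ are irreducible if $\dim f(X)>c$, and are smooth if $X$ is smooth and $f$ is unramified. Cohomology with coefficients in $\mu_m$ is flat cohomology.

\section{Comparison of logarithmic forms on $X$ and on its generic section}

In this section $X$ is a smooth variety of dimension $n$, and $f\colon X\to\PP^N$ satisfies the following condition, for some $r\ge2$.

\smallskip
\noindent$(\mathrm H_r)$\quad \emph{$f$ is a smooth morphism $X\to X_1$ followed by an unramified morphism $X_1\to\PP^N$, where $X_1$ is a smooth variety of dimension $r$.}
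\smallskip

\noindent Thus $df$ has rank $r$ everywhere. The case $X\ne X_1$ is needed only for the Brauer group.

Let $I\subset X\times\Pd$ be the universal hyperplane section; it is a projective bundle over $X$. Put $F=k(\Pd)$, choose an algebraic closure $\bar F$, and put $Y=I\times_{\Pd}\Spec\bar F$. This is the \emph{geometric generic section}. It is a smooth variety over $\bar F$, flat over $X$. Let $K\subset K'$ be the function fields of $X$ and $Y$. Since $k$ and $\bar F$ are perfect, differentials over them are absolute differentials. A $j$-form of a field is called \emph{logarithmic} if it is a sum of forms $\dlog g_1\wedge\dots\wedge\dlog g_j$.

\begin{theorem}\label{forms}
Let $1\le j\le r-2$. Let $\omega\in\Omega^j_{K'}$ be a logarithmic form which is regular at every point of codimension one of $Y$ lying over the generic point of $X$. Then $\omega$ is the image of a unique $\theta\in\Omega^j_K$, and $\theta$ is logarithmic.
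\end{theorem}

\begin{para}\label{setup}
We first fix notation. Choose homogeneous coordinates such that $f=(1:x_1:\dots:x_N)$ with $x_i\in K$. The $dx_i$ span a subspace of dimension $r$ of $V=\Omega^1_K$. The generic fibre $\Pi$ of $I\to X$ is $\PP^{N-1}_K$, with coordinates $\lambda_1,\dots,\lambda_N$. Consider
\[
a=\sum\lambda_i\,dx_i\colon\ \cO_\Pi(-1)\longrightarrow V\otimes_K\cO_\Pi .
\]
Let $\Pi^\circ$ be the open set where $a$ does not vanish, and $\cQ$ the cokernel of $a$ on $\Pi^\circ$. By the Jacobian criterion, $I\to\Pd$ is smooth at the points of $\Pi^\circ$, and $\cQ$ is the restriction of $\Omega^1_{I/\Pd}$.

Choose a basis $e_1,\dots,e_n$ of $V$ whose first $r$ vectors span the same space as the $dx_i$. Then $a=a_1e_1+\dots+a_re_r$, where the $a_s$ are independent linear forms in $\lambda$. Put $b_s=a_s/a_1\in k(I)$ for $s\le r$, put $b_s=0$ for $s>r$, and put $b=\sum b_se_s$. Then $b_1=1$, the elements $b_2,\dots,b_r$ are algebraically independent over $K$, and
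\[
\Omega^1_{K'}=(V\otimes_KK')/K'b .
\]
Hence $\omega\mapsto b\wedge\omega$ embeds $\Omega^j_{K'}$ in $\Lambda^{j+1}V\otimes K'$.

Let $\bar K$ be the algebraic closure of $K$ in an algebraic closure of $K'$. We shall use the following fact:
\begin{equation}\label{inj}
\text{if }\theta\in\Lambda^iV\otimes\bar K,\quad i\le r-1\quad\text{and}\quad b\wedge\theta=0,\quad\text{then }\theta=0 .
\end{equation}
Indeed, $b_1,\dots,b_r$ are linearly independent over $\bar K$. So $e_s\wedge\theta=0$ for all $s\le r$, and $\theta$ is divisible by $e_1\wedge\dots\wedge e_r$. In particular $\Omega^i_K\to\Omega^i_{K'}$ is injective for $i\le r-1$.
\end{para}

The theorem will follow from three lemmas. Choose a finite extension $F_1\subset\bar F$ of $F$ such that the functions $g$ in a logarithmic expression of $\omega$ belong to the field $\Phi=k(I)\otimes_FF_1$. We regard $\omega$ as an element of $\Omega^j_{\Phi/F_1}=\Lambda^j\cQ\otimes\Phi$.

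\begin{lemma}\label{nopole}
The form $\omega$ is a regular section of the inverse image of $\Lambda^j\cQ$ on the normalization of $\Pi^\circ$ in $\Phi$.
\end{lemma}

\begin{proof}
By normality it suffices to consider a point $t$ of codimension one, with local ring $\cO_t$. It lies over a point $\xi\in\Pi^\circ$ which has codimension one in $I$. Let $\delta$ be the image of $\xi$ in $\Pd$.

Suppose that $\delta$ is the generic point. The normalization of $I_F$ in $\Phi$ is the smooth variety $I_{F_1}$. So $t$ is a point of codimension one of $I_{F_1}$, lying over the generic point of $X$. As $Y\to I_{F_1}$ is integral and faithfully flat, the hypothesis shows that $\omega$ is regular at $t$.

Suppose that $\delta$ is not the generic point. Since $I\to\Pd$ is flat at $\xi$, the point $\delta$ has codimension one and $\xi$ is a generic point of $I_\delta$. The ring $R=\cO_t\cap F_1$ is a discrete valuation ring dominating $\cO_{\Pd,\delta}$, with finite residue extension. Let $\pi$ be a uniformizer of $R$. The ring $\cO_t$ dominates the local ring $A$ of a point of $I\times_{\Pd}\Spec R$ lying over $\xi$. That point is a generic point of the closed fibre, and the scheme is smooth over $R$ there. Hence $A$ is a discrete valuation ring with uniformizer $\pi$ and fraction field $\Phi$, so that $A=\cO_t$.

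Every $g\in\Phi^*$ is therefore of the form $\pi^\nu u$ with $u\in A^*$. Since $\pi\in F_1$, we have $\dlog g=\dlog u$ in $\Omega^1_{\Phi/F_1}$. Thus $\omega$ belongs to $\Omega^j_{A/R}=\Lambda^j\cQ\otimes\cO_t$.
\end{proof}

For a projective variety $S$ over an algebraically closed field of characteristic $p$, let $S^+$ be its normalization in an algebraic closure of its function field. The theorem of Hochster and Huneke \cite[Theorem 1.2]{HH} states that, for $\cO(1)$ ample on $S$,
\begin{equation}\label{HH}
H^i(S^+,\cO(m))=0\qquad\text{for }0<i<\dim S\text{ and all }m\in\ZZ .
\end{equation}

\begin{lemma}\label{constant}
Let $T$ be a variety over $\bar K$, finite and surjective over $\Pi_{\bar K}$, and let $T^\circ$ be the inverse image of $\Pi^\circ$. If $1\le j\le r-2$, every section $\sigma$ of $\Lambda^j\cQ$ on $T^\circ$ is the image of an element of $\Lambda^jV\otimes\bar K$.
\end{lemma}

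\begin{proof}
We work over $\bar K$ and write $V$ for $V\otimes\bar K$. Let $\Lambda\subset\Pi_{\bar K}$ be a general linear subspace of dimension $j+1$. It lies in $\Pi^\circ$, because the zero locus of $a$ has codimension $r\ge j+2$. Its reduced inverse image $S\subset T$ is irreducible by Bertini's theorem. On $S^+$ we have the exact Koszul complex of $a$:
\[
0\to\cO(-j)\to V\otimes\cO(1-j)\to\dots\to\Lambda^{j-1}V\otimes\cO(-1)\to\Lambda^jV\otimes\cO\to\Lambda^j\cQ\to0 .
\]
By \eqref{HH}, $H^i(S^+,\cO(-i))=0$ for $1\le i\le j$. Also $H^0(S^+,\cO)=\bar K$. Therefore $\Lambda^jV\to H^0(S^+,\Lambda^j\cQ)$ is surjective. We obtain $\theta_\Lambda\in\Lambda^jV$ which has the same value as $\sigma$ at every closed point of $S$.

There is a dense open set $U\subset T^{j+2}$ of tuples $(t_0,\dots,t_{j+1})$ whose images span such a $\Lambda$. Fix $t_0,\dots,t_j$ such that the open set of $t\in T$ with $(t_0,\dots,t_j,t)\in U$ is not empty. The lines $a(t_0),\dots,a(t_j)$ in $V$ are independent, and a $j$-vector divisible by $j+1$ independent vectors is zero. So an element of $\Lambda^jV$ is determined by its values at $t_0,\dots,t_j$. Hence $\theta_\Lambda$ does not depend on $t$. It agrees with $\sigma$ on a dense open set, and therefore everywhere.
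\end{proof}

\begin{lemma}\label{descent}
Let $j\le r-2$ and $\theta\in\Lambda^jV\otimes\bar K$. If $b\wedge\theta\in\Lambda^{j+1}V\otimes K'$, then $\theta\in\Lambda^jV$.
\end{lemma}

\begin{proof}
A finite separable extension $K_1$ of $K$ is the function field of a variety $X'$ \'etale over $X$. This variety also satisfies $(\mathrm H_r)$, so its geometric generic section $X'\times_XY$ is integral. Hence $K_1\otimes_KK'$ is a field. It follows that every $\gamma\in\Aut(\bar K/K)$ extends to an automorphism of the algebraic closure of $K'$ which fixes $K'$. Then $b\wedge(\gamma\theta-\theta)=0$, and $\gamma\theta=\theta$ by \eqref{inj}. So the coordinates $\theta_J$ of $\theta$, indexed by the subsets $J\subset\{1,\dots,n\}$ with $j$ elements, are purely inseparable over $K$.

Let $q$ be the least power of $p$ such that all the $u_J=\theta_J^q$ lie in $K$, and suppose that $q>1$. Let $J'$ be a subset with $j+1$ elements. The coordinate $\sum_{s\in J'}\pm b_s\theta_{J'-\{s\}}$ of $b\wedge\theta$ lies in $K'$, so its $q$-th power has zero differential in $\Omega^1_{K'}$. This means that
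\begin{equation}\label{diff}
\sum_{s\in J'}\pm\, b_s^q\,du_{J'-\{s\}}\ \in\ K'b\qquad\text{in }V\otimes K' .
\end{equation}
The sum lies in $V_1\otimes K'$, where $V_1\subset V$ is spanned by $j+1<r$ vectors. But $b\notin V_1\otimes K'$, for otherwise $V_1$ would contain $e_1,\dots,e_r$. So the sum \eqref{diff} is zero.

Since $b_1^q,\dots,b_r^q$ are linearly independent over $K$, we get $du_{J'-\{s\}}=0$ whenever $s\in J'$ and $s\le r$. Every $J$ has this form, because $j<r$. Thus all the $u_J$ are $p$-th powers in $K$, which contradicts the choice of $q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{forms}]
Let $T$ be the normalization of $\Pi_{\bar K}$ in the compositum $\Phi\bar K$. By Lemmas \ref{nopole} and \ref{constant}, there is $\theta\in\Lambda^jV\otimes\bar K$ with $b\wedge\theta=b\wedge\omega$. By Lemma \ref{descent}, $\theta$ lies in $\Omega^j_K$. Its image is $\omega$, and it is unique by \eqref{inj}.

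A form of a field of characteristic $p$ is logarithmic if and only if it is closed and fixed by the Cartier operator $C$. This is due to Cartier for $j=1$; see \cite[Theorem 2.1]{BK} in general. Now $d$ and $C$ commute with field extensions, and $\Omega^i_K\to\Omega^i_{K'}$ is injective for $i=j,j+1$. Hence $d\theta=0$ and $C\theta=\theta$.
\end{proof}

To pass from $K$ to $X$ we need one more lemma.

\begin{lemma}\label{divisor}
Let $\zeta\in X$ be a point of codimension one, and $z$ a uniformizer at $\zeta$. There is a point $y\in Y$ of codimension one, lying over $\zeta$, at which $z$ is a uniformizer, and such that $\Omega^i_X\otimes\kappa(\zeta)\to\Omega^i_Y\otimes\kappa(y)$ is injective for $i\le r-1$.
\end{lemma}

\begin{proof}
Let $\Delta$ be the closure of $\zeta$. The differential of $f|_\Delta$ has generic rank $\ge r-1\ge1$, so $I\times_X\Delta\to\Pd$ is smooth at the generic point of its source. Hence $Y\times_X\Delta$ is non-empty and generically reduced. Take for $y$ one of its generic points; then $z$ is a uniformizer at $y$. The point $y$ lies over the generic point of the fibre $\PP^{N-1}_{\kappa(\zeta)}$ of $I\to X$. So the proof of \eqref{inj}, with $\kappa(\zeta)$ in place of $K$ and $\Omega^1_X\otimes\kappa(\zeta)$ in place of $V$, gives the last assertion.
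\end{proof}

Write $H^0(X,\Omega^j_{\log})$ for the group of logarithmic $j$-forms which are regular on $X$.

\begin{corollary}\label{logLef}
Let $j\ge1$. The map $H^0(X,\Omega^j_{\log})\to H^0(Y,\Omega^j_{\log})$ is bijective for $j\le r-2$ and injective for $j=r-1$.
\end{corollary}

\begin{proof}
By Lemma \ref{divisor}, a form of degree $\le r-1$ with a pole on $X$ has a pole on $Y$. Apply Theorem \ref{forms} and \eqref{inj}.
\end{proof}

\section{The condition $\Root(X,Z)$}

Let $X$ be a smooth variety over an algebraically closed field, $L$ a line bundle on $X$, and $m$ a prime. We denote by $R_m(X,L)$ the set of isomorphism classes of pairs $(M,\varphi)$, where $M$ is a line bundle and $\varphi\colon M^{\otimes m}\to L$ is an isomorphism. This set is non-empty exactly when the Kummer class $\partial L\in H^2(X,\mu_m)$ vanishes, and it is then a torsor under $H^1(X,\mu_m)$. If $L=\cO(D)$ and $K$ is the function field, choosing a rational section of $M$ gives
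\begin{equation}\label{roots}
R_m(X,L)=\{g\in K^*/K^{*m}:\ \dv g+D\equiv0\bmod m\}.
\end{equation}

\begin{definition}
Let $Z$ be a smooth variety over an algebraically closed extension of the ground field of $X$, and let $Z\to X$ be a morphism over that ground field. We say that $\Root(X,Z)$ holds if $R_m(X,L)\to R_m(Z,L_Z)$ is bijective for every line bundle $L$ on $X$ and every prime $m$.
\end{definition}

Given $Z'\to Z\to X$ with $\Root(Z,Z')$, the conditions $\Root(X,Z)$ and $\Root(X,Z')$ are equivalent. Also, $\Root(X,Z)$ implies that the cokernel of $\Pic(X)\to\Pic(Z)$ is torsion-free: if $M^{\otimes m}\simeq L_Z$, then $M$ comes from an $m$-th root of $L$.

\begin{proposition}\label{proots}
Assume $(\mathrm H_r)$ with $r\ge3$, and let $Y$ be the geometric generic section. Then $R_p(X,L)\to R_p(Y,L_Y)$ is bijective for every $L$.
\end{proposition}

\begin{proof}
We use \eqref{roots}, with $L=\cO(D)$. The kernel of $\dlog$ is $K^{*p}$ in $K^*$ and $K'^{*p}$ in $K'^*$. So injectivity follows from that of $\Omega^1_K\to\Omega^1_{K'}$.

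Let $g'\in R_p(Y,L_Y)$. No component of $D_Y$ lies over the generic point of $X$, so $\dlog g'$ satisfies the hypothesis of Theorem \ref{forms}. Hence $g'\equiv g$ modulo $K'^{*p}$ for some $g\in K^*$. With $\zeta$ and $y$ as in Lemma \ref{divisor}, the coefficient of $\dv g+D$ at $\zeta$ equals that of $\dv g+D_Y$ at $y$, which is divisible by $p$. Thus $g\in R_p(X,L)$.
\end{proof}

For the other primes we use Deligne's weak Lefschetz theorem (cf.\ \cite[A.5]{Ka}). We recall the proof in the case that we need.

\begin{proposition}\label{deligne}
Let $f$ be unramified, $n=\dim X\ge2$, and $\Lambda=\mu_{\ell^\nu}$. Then $H^i(X,\Lambda)\to H^i(Y,\Lambda)$ is bijective for $i\le n-2$ and injective for $i=n-1$.
\end{proposition}

\begin{proof}
Choose a dense open immersion $\iota\colon X\to\bar X$ with $\bar X$ finite over $\PP^N$, and let $\bar Y$ be the geometric generic section of $\bar X$. Up to a universal homeomorphism, $\bar Y\to\bar X$ is a limit of smooth morphisms. So $R\Gamma(\bar Y,R\iota_*\Lambda)=R\Gamma(Y,\Lambda)$ by smooth base change. Also $R\Gamma(X,\Lambda)=R\Gamma(X_{\bar F},\Lambda)$.

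It therefore suffices to show that $H^i_c(U,R\iota_*\Lambda)=0$ for $i<n$, where $U=\bar X_{\bar F}-\bar Y$. Up to a twist, this group is dual to $H^{2n-i}(U,\iota_!\Lambda)$. The latter vanishes for $i<n$ by Artin's theorem, since $U$ is affine of dimension $n$.
\end{proof}

\emph{From here to the end of Section 4, $X$ is a smooth variety of dimension $n\ge3$ and $f$ is unramified.} In particular $X$ is quasi-projective. Put $B_c=\Pd^{\,c}$, and let $\cZ_c\subset X\times B_c$ be the family of intersections of $c$ hyperplane sections. Its geometric generic fibre over $B_c$ is obtained by taking the geometric generic section $c$ times. The two propositions thus give the following.

\begin{corollary}\label{generic}
For $c\le n-2$, the geometric generic fibre $Z$ of $\cZ_c\to B_c$ satisfies $\Root(X,Z)$. The map $H^i(X,\mu_{\ell^\nu})\to H^i(Z,\mu_{\ell^\nu})$ is bijective for $i<\dim Z$ and injective for $i=\dim Z$.\qed
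\end{corollary}

\section{Comparison of $\Pic(X)$ and $\Pic(Z)$: injectivity and torsion}

\begin{proposition}\label{general}
For $1\le c\le n-2$ and general $b\in B_c(k)$, the fibre $Z_b$ of $\cZ_c$ is a smooth variety satisfying $\Root(X,Z_b)$.
\end{proposition}

\begin{proof}
Suppose first that $c=n-2$. The geometric generic fibre is a smooth surface, so it is the complement of a strict normal crossings divisor in a smooth projective surface. Spread this out. We obtain a smooth variety $S$, dominant and generically finite over $B_c$, and a smooth projective family $\tilde\cZ\to S$ with connected geometric fibres. In it, $\cZ_c\times_{B_c}S$ is the complement of a relative strict normal crossings divisor $\sum D_i$, and each $D_i$ has connected geometric fibres. Let $\bar\eta$ be the geometric generic point of $S$.

Let $\pi\colon\cZ_c\times_{B_c}S\to S$ be the projection. For every $\ell\ne p$, the sheaves $R^i\pi_*\mu_\ell$ are locally constant and commute with base change \cite[Th.\ finitude, Appendice]{SGA4h}. The map to $R^i\pi_*\mu_\ell$ from the constant sheaf $H^i(X,\mu_\ell)$ is bijective for $i=1$ and injective for $i=2$ at $\bar\eta$, hence at every point. So $R_\ell(X,L)\to R_\ell(Z_s,L)$ is bijective for all $L$, all $\ell\ne p$ and all $s\in S(k)$.

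For the prime $p$, the condition on $L$ depends only on its class in $\Pic(X)/p$. By Corollary \ref{generic} this group embeds in $\Pic(Z_{\bar\eta})/p$, which is finite, being a quotient of $\Pic(\tilde Z_{\bar\eta})/p$. So it suffices to treat one $L$ at a time.

Extend the inverse image of $L$ to a line bundle $\tilde L$ on the regular scheme $\tilde\cZ$. Let $\mathcal R$ be the disjoint union, over the families of integers $0\le m_i<p$, of the inverse images of the sections $\tilde L(\sum m_iD_i)$ under multiplication by $p$ on the Picard scheme of $\tilde\cZ/S$. It is separated and of finite type over $S$ \cite[XIII 3.6]{SGA6}, with finite fibres. By \eqref{roots}, the points of its fibre over a geometric point $s$ are the elements of $R_p(Z_s,L)$.

Each element of $R_p(X,L)$ defines a section of $\mathcal R$: extend the root to $\tilde\cZ$, and twist it by the $D_i$ so that $0\le m_i<p$. By Corollary \ref{generic}, these sections are pairwise distinct at $\bar\eta$ and exhaust the fibre there. They are finite in number, so by Chevalley's theorem the same holds over a dense open subset of $S$. The image of that subset contains a dense open subset of $B_c$. This settles the case $c=n-2$.

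Now let $c<n-2$, and let $U\subset B_{n-2}=B_c\times B_{n-2-c}$ be the open set just found. For general $b\in B_c$, the section $Z_b$ is a smooth variety and the fibre $U_b$ is non-empty. So $U_b$ meets the open set which the first case provides for $Z_b$. We obtain a surface $Z'\subset Z_b$ with $\Root(X,Z')$ and $\Root(Z_b,Z')$, whence $\Root(X,Z_b)$.
\end{proof}

\begin{para}\label{alb}
We recall the structure of the Picard group of a smooth quasi-projective variety $Z$ over $k$. Let $\bar Z$ be a normal projective compactification, $Z\to\Alb(Z)$ the universal morphism to an abelian variety, and $A(Z)$ the dual of $\Alb(Z)$. Inverse image identifies $A(Z)(k)$ with a subgroup of $\Cl(\bar Z)$, and the quotient is finitely generated (Weil, N\'eron; see \cite[Theorem 17]{Ko} or \cite{BGS}). This has two consequences.

(a) The map $A(Z)(k)\to\Pic(Z)$ has finitely generated kernel and cokernel. Its image is the largest divisible subgroup of $\Pic(Z)$. We denote the cokernel by $\NS(Z)$.

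(b) The map $A(Z)[\ell]=H^1(\Alb(Z),\mu_\ell)\to H^1(Z,\mu_\ell)$ is injective. Indeed it factors through $\Cl(\bar Z)[\ell]=H^1(\bar Z_{\rm reg},\mu_\ell)$, which embeds in $H^1(Z,\mu_\ell)$.

Finally, $\cO(Z)^*/k^*$ is finitely generated, since it embeds in the group of divisors supported on $\bar Z-Z$.
\end{para}

\begin{proposition}\label{free}
Let $Z\to X$ be a morphism of smooth quasi-projective varieties over $k$ satisfying $\Root(X,Z)$. Then $\Pic(X)\to\Pic(Z)$ is injective, and its cokernel $Q$ is free of finite rank.
\end{proposition}

\begin{proof}
The map $H^1(X,\mu_\ell)\to H^1(Z,\mu_\ell)$ is injective. By \ref{alb}(b), the homomorphism $\rho\colon A(X)\to A(Z)$ is injective on $\ell$-torsion, so it has finite kernel. By \ref{alb}(a), the kernel of $\Pic(X)\to\Pic(Z)$ is finitely generated.

Let $N$ be the group of isomorphism classes of pairs $(L,\tau)$, where $L$ is a line bundle on $X$ and $\tau\colon\cO_Z\to L_Z$ is an isomorphism. The exact sequence
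\[
\cO(Z)^*/k^*\longrightarrow N\longrightarrow\Pic(X)\longrightarrow\Pic(Z)
\]
shows that $N$ is finitely generated. It is also divisible. Indeed, for any prime $m$, the pair $(\cO_Z,\tau)$ is an $m$-th root of $L_Z$. It is therefore isomorphic to the inverse image of an $m$-th root $M$ of $L$, and the isomorphism is a trivialization $\tau'$ of $M_Z$ with $(M,\tau')^{\otimes m}\simeq(L,\tau)$. Hence $N=0$, which proves injectivity.

We already know that $Q$ is torsion-free. Consider the abelian variety $C=A(Z)/\rho A(X)$. By \ref{alb}(a), applied to $X$ and to $Z$, the kernel of $C(k)\to Q$ is finitely generated. It contains all the torsion of $C(k)$, so $C=0$. Thus $Q$ is a quotient of $\NS(Z)$, and is finitely generated.
\end{proof}

\section{Comparison of $\Pic(X)$ and $\Pic(Z)$: the main theorem}

\begin{theorem}\label{main}
Let $X$ be a smooth variety over $k$, and $X\to\PP^N$ an unramified morphism, for example a locally closed immersion. Let $Z$ be a general linear section of $X$, of given dimension.
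\begin{enumerate}
\item[(i)] If $\dim Z\ge2$, the map $\Pic(X)\to\Pic(Z)$ is injective, and its cokernel is free of finite rank.
\item[(ii)] If $\dim Z\ge3$, this map is bijective.
\end{enumerate}
\end{theorem}

Assertion (i) follows from Propositions \ref{general} and \ref{free}. For (ii) it remains to compare ranks. We begin with the geometric generic section.

\begin{lemma}\label{galois}
Let $c\le n-3$ and $F=k(B_c)$, and let $Z$ be the geometric generic fibre of $\cZ_c$. Then $\Aut(\bar F/F)$ acts trivially on $H^2(Z,\ZZ_\ell(1))$, and $\NS(X)\to\NS(Z)$ has finite cokernel.
\end{lemma}

\begin{proof}
The first assertion holds because this cohomology comes from $X$ (Corollary \ref{generic}). The group $\NS(Z)\otimes\ZZ_\ell=\varprojlim\Pic(Z)/\ell^\nu$ embeds in $H^2(Z,\ZZ_\ell(1))$, so the action on $\NS(Z)_\QQ$ is trivial as well.

A prime divisor $D$ of $Z$ lies over a prime divisor of the generic fibre $Z_F$, whose inverse image is a positive combination of the conjugates of $D$. Hence $\NS(Z)_\QQ$ is spanned by the image of $\Pic(Z_F)$, which is a quotient of $\Pic(\cZ_c)$. Now $\cZ_c$ is a fibre product of projective bundles over $X$, and its Picard group is generated by $\Pic(X)$ and $\Pic(B_c)$. The latter group dies on $Z_F$.
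\end{proof}

In a family, Picard numbers may jump on a dense set of points, and over $\overline{\mathbf F}_p$ they may jump at every closed point. We exclude this by the following theorem of Ambrosi \cite[Theorem 1.4.2.2]{Am}.

\smallskip
\emph{Let $k_0$ be an infinite finitely generated field of characteristic $p$, let $S_0$ be a smooth geometrically connected variety over $k_0$, and let $\mathcal T\to S_0$ be smooth and projective. Let $s\in S_0$ be a point such that the image of $\pi_1(s)$ in $\mathrm{GL}(H^2(T_{\bar\eta},\QQ_\ell(1)))$ is open in the image of $\pi_1(S_0)$. Then the specialization map $\NS(T_{\bar\eta})_\QQ\to\NS(T_{\bar s})_\QQ$ is bijective.}

\begin{lemma}\label{nojump}
Let $S$ be a smooth variety over $k$, and $\mathcal T\to S$ a smooth projective family of varieties. Suppose that $\pi_1(S)$ acts on $H^2(T_{\bar\eta},\QQ_\ell(1))$ through a finite group. Then $\NS(T_{\bar\eta})_\QQ\to\NS(T_s)_\QQ$ is bijective for every $s\in S(k)$.
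\end{lemma}

\begin{proof}
Neither the hypothesis nor the conclusion changes when the algebraically closed field $k$ is enlarged. So we may assume that $\mathcal T$, $S$ and $s$ descend to an infinite finitely generated subfield $k_0$. The group $\pi_1(S_0)$ is generated by $\pi_1(s)$ and by the geometric fundamental group, a normal subgroup with finite image. So the image of $\pi_1(s)$ is closed and of finite index in that of $\pi_1(S_0)$, hence open. Ambrosi's theorem applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(ii)]
Suppose first that $\dim Z=3$, so that $c=n-3$. By Cossart and Piltant \cite{CP}, a projective threefold over an algebraically closed field has a projective resolution which is an isomorphism over its smooth locus. So the geometric generic fibre $Z_{\bar\eta}$ of $\cZ_c$ is an open subset of a smooth projective threefold.

Spread this out to a smooth projective family $\tilde\cZ\to S$ containing $\cZ_c\times_{B_c}S$, with $S$ smooth, and dominant and generically finite over $B_c$. We may assume that the complement is the union of relative divisors $D_i$ with integral geometric fibres, and of a closed set which has codimension $\ge2$ in every fibre. For every geometric point $s$ of $S$ we then have
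\begin{equation}\label{boundary}
\NS(Z_s)_\QQ=\NS(\tilde Z_s)_\QQ\Big/\sum\QQ\,D_{i,s}.
\end{equation}

We claim that the monodromy of $H=H^2(\tilde Z_{\bar\eta},\QQ_\ell(1))$ is finite. Let $h$ be a relatively ample class. The form $(x,y)\mapsto x\cdot y\cdot h$ on $H$ is invariant. By the Hodge index theorem it is non-degenerate on $H_1=\NS(\tilde Z_{\bar\eta})\otimes\QQ_\ell$. So $H=H_1\oplus H_1^\perp$, and both summands are invariant. The action on $H_1$ is finite, since $H_1$ is spanned by finitely many divisors. The kernel of $H\to H^2(Z_{\bar\eta},\QQ_\ell(1))$ is spanned by the $D_i$, so it lies in $H_1$. Thus $H_1^\perp$ embeds in $H^2(Z_{\bar\eta},\QQ_\ell(1))$, and the action on it is trivial by Lemma \ref{galois}. This proves the claim.

By Lemma \ref{nojump}, formula \eqref{boundary} and Lemma \ref{galois}, we have for every $s\in S(k)$
\[
\rk\NS(Z_s)=\rk\NS(Z_{\bar\eta})\le\rk\NS(X).
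\]
For general $s$, assertion (i) gives $\Pic(Z_s)\simeq\Pic(X)\oplus Q$ with $Q$ free. Dividing by the largest divisible subgroups, we get $\NS(Z_s)\simeq\NS(X)\oplus Q$. Hence $Q=0$.

If $\dim Z>3$, argue as at the end of the proof of Proposition \ref{general}. There is a threefold section $Z'\subset Z$ such that $\Pic(X)\to\Pic(Z')$ and $\Pic(Z)\to\Pic(Z')$ are both bijective.
\end{proof}

\section{Applications to class groups and to the Brauer group}

\begin{corollary}\label{class}
Let $X\subset\PP^N$ be a normal locally closed subvariety, and $H$ a general hyperplane. The map $\Cl(X)\to\Cl(X\cap H)$ is bijective if $\dim X\ge4$. If $\dim X=3$, it is injective with free cokernel of finite rank.
\end{corollary}

\begin{proof}
The general section is normal \cite{Sei}, and its intersection with the singular locus of $X$ has codimension $\ge2$ in it. So the map in question is $\Pic(X_{\rm reg})\to\Pic(X_{\rm reg}\cap H)$.
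\end{proof}

Applied to an affine variety, this is a Bertini theorem for unique factorization.

\begin{corollary}
Let $A$ be a factorial $k$-algebra of dimension $\ge4$, generated by $x_1,\dots,x_N$. For general $(c_0,\dots,c_N)\in k^{N+1}$, the ring $A/(c_0+c_1x_1+\dots+c_Nx_N)$ is factorial.\qed
\end{corollary}

\begin{corollary}[Noether--Lefschetz]
Suppose that $k$ is uncountable. Let $X$ be a normal projective threefold, $L$ a very ample line bundle, and $d=4$ or $d\ge6$. For very general $Y\in|L^{\otimes d}|$, the map $\Cl(X)\to\Cl(Y)$ is bijective.
\end{corollary}

\begin{proof}
Under these hypotheses the cokernel is a torsion group, by \cite[Theorem 1.1(2)]{Ji}. Apply Corollary \ref{class} to the embedding given by $L^{\otimes d}$.
\end{proof}

\begin{theorem}\label{brauer}
Let $X$ be a smooth variety of dimension $n$, unramified over $\PP^N$, and let $Y$ be its geometric generic hyperplane section.
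\begin{enumerate}
\item[(i)] If $n\ge3$ and $m$ is any prime, $H^i(X,\mu_m)\to H^i(Y,\mu_m)$ is bijective for $i=1$ and injective for $i=2$.
\item[(ii)] If $n\ge4$, the map $\Br(X)\to\Br(Y)$ is injective.
\end{enumerate}
\end{theorem}

\begin{proof}
(i) By Corollary \ref{generic}, only the case $m=p$, $i=2$ remains. Let $\gamma\in H^2(X,\mu_p)$ satisfy $\gamma_Y=0$. Since $X$ is quasi-projective, Gabber's theorem \cite{dJ} shows that the image of $\gamma$ in $H^2(X,\Gm)$ is the class of a Severi--Brauer scheme $\pi\colon X'\to X$. Then $\gamma_{X'}=\partial L$ for some line bundle $L$ on $X'$.

The variety $X'$ satisfies $(\mathrm H_n)$, and its geometric generic section is $X'\times_XY$. On that section $\partial L$ vanishes, so $L$ has a $p$-th root there. By Proposition \ref{proots} it has one on $X'$, so $\gamma_{X'}=0$. Finally $\pi_*\mu_p=\mu_p$ and $R^1\pi_*\mu_p=0$, so $\pi^*$ is injective on $H^2$. Hence $\gamma=0$.

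(ii) The cokernel of $\Pic(X)\to\Pic(Y)$ is torsion-free. By Lemma \ref{galois} it has a divisible subgroup of finite index, so it is divisible. As $\Br(X)$ is a torsion group, it suffices to consider $\alpha\in\Br(X)$ killed by a prime $m$, with $\alpha_Y=0$. Lift $\alpha$ to $\gamma\in H^2(X,\mu_m)$. Then $\gamma_Y=\partial M$ with $M\in\Pic(Y)$, and by divisibility $\partial M=\partial L_Y$ for some $L\in\Pic(X)$. By (i), $\gamma=\partial L$, so $\alpha=0$.
\end{proof}

\section{Smooth hyperplane sections for which the theorem fails}

The failure of Kodaira's theorem is known to affect the Lefschetz theorem for Nori's fundamental group scheme \cite{BH}, \cite{La}. We show that the theorem for the Picard group itself fails, both for injectivity and for surjectivity.

\begin{theorem}\label{example}
Let $q>1$ be a power of $p$, and let $n\ge4$ and $m\ge1$ be integers. There exist a smooth projective variety $X\subset\PP^{2n+1}$ of dimension $n$, and a smooth hyperplane section $Y$, with the following properties.
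\begin{enumerate}
\item[(i)] The kernel and the cokernel of $\Pic(X)\to\Pic(Y)$ are cyclic of order $q$.
\item[(ii)] Every line bundle on $Y$ extends to the divisor $mY$.
\end{enumerate}
\end{theorem}

We adapt the construction of Godeaux and Serre \cite{Se} to a group scheme which degenerates along a hyperplane.

\begin{para}
Put $P=\PP^{2n+1}$. Let $y$ be a non-zero linear form, $P_0$ the hyperplane $y=0$, and $\mathcal A=\cO_P(-m)$. Let $G$ be the closed subscheme $a^q=0$ of the total space of $\mathcal A$. The law
\[
a*a'=a+a'+y^maa'
\]
makes $G$ a finite flat infinitesimal group scheme over $P$. The homomorphism
\[
\chi\colon G\to\mu_q,\qquad\chi(a)=1+y^ma,
\]
is an isomorphism over $P-P_0$, and is trivial over the divisor $mP_0$. The fibres of $G$ over $P_0$ are isomorphic to $\alpha_q$.

Let $G$ act on $(\mathcal A\oplus\cO_P)^{n+1}$, with coordinates $(z_i,t_i)$, by
\[
(z_i,t_i)\longmapsto(z_i+au_i,\ t_i),\qquad\text{where }u_i=t_i+y^mz_i .
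\]
This is a linear action, because $u_i$ is multiplied by $\chi(a)$. Let $\mathbf V\to P$ be the bundle of lines in this representation. Let $\mathbf V^\circ$ be the open set where some $t_i$ is non-zero and some $u_i$ is non-zero. Its complement has codimension $n+1$ in every fibre. The action on $\mathbf V^\circ$ is free. Indeed, if $a$ multiplies a point with values in some ring by a scalar, the $t_i$ show that the scalar is $1$, and then the $u_i$ show that $a=0$.

Let $E$ be an ordinary elliptic curve, and fix an embedding $\mu_q\subset E$. Let $G$ act diagonally on $\mathbf V\times E$, the action on $E$ being translation through $\chi$. The quotient $W=(\mathbf V\times E)/G$ is a projective variety homeomorphic to $\mathbf V\times E$. Let $W^\circ$ be the image of $\mathbf V^\circ\times E$. The map $\mathbf V^\circ\times E\to W^\circ$ is a $G$-torsor. By flat descent $W^\circ$ is smooth over $P$, and its fibres are irreducible. A subscript $0$ will denote restriction to $P_0$.
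\end{para}

\begin{lemma}\label{PicW}
The kernel and the cokernel of $\Pic(W^\circ)\to\Pic(W^\circ_0)$ are cyclic of order $q$. Every line bundle on $W_0^\circ$ extends to $W^\circ\times_PmP_0$.
\end{lemma}

\begin{proof}
We have
\[
\Pic(\mathbf V^\circ\times E)=\Pic(\mathbf V_0^\circ\times E)=\ZZ^2\oplus\Pic(E),
\]
where $\ZZ^2$ is generated by the $G$-linearized bundles $\cO_P(1)$ and $\cO_{\mathbf V}(1)$. Line bundles on $W^\circ$ and $W_0^\circ$ are $G$-linearized line bundles on these two products. Forgetting the linearization gives maps
\[
\phi\colon\Pic(W^\circ)\to\ZZ^2\oplus\Pic(E),\qquad\phi_0\colon\Pic(W_0^\circ)\to\ZZ^2\oplus\Pic(E),
\]
compatible with restriction.

The direct image on $P$ of the structure sheaf of $\mathbf V^\circ\times E$ is $\cO_P$, and this persists after the flat base change $G\to P$. So the linearizations of the trivial bundle are the characters of $G$, and $\ker\phi=\Hom_P(G,\Gm)$. Likewise $\ker\phi_0=\Hom_{P_0}(G_0,\Gm)$. The second group is zero, because $P_0$ is reduced and $\alpha_q$ has no non-trivial character over a field. By flatness, the first embeds in the character group $\ZZ/q$ of $G$ over $P-P_0$. It contains $\chi$, so it equals $\ZZ/q$.

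Over $P_0$ the action on $E$ is trivial, so $\phi_0$ is surjective. Thus $\phi_0$ is bijective, and it identifies the restriction map with $\phi$. The action on $E$ is still trivial over $mP_0$, which gives the last assertion of the lemma.

It remains to find the image of $\phi$. It contains $\ZZ^2$ and the inverse images of the line bundles on $E/\mu_q$. These inverse images are exactly the line bundles on $E$ of degree divisible by $q$. Conversely, suppose that the inverse image of $M\in\Pic(E)$ is linearized. Restrict the linearization to $G_x\times\{v\}\times E$, where $v\in\mathbf V^\circ(k)$ lies over a point $x\notin P_0$. We find that $\mu_q$ lies in the subgroup scheme of translations preserving $M$, which is the kernel of multiplication by $\deg M$. So $q$ divides $\deg M$, and the cokernel of $\phi$ is $\ZZ/q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{example}]
Embed $W$ in a projective space, and let $X$ be its intersection with $c=\dim W-n$ general hyperplanes. Since $W-W^\circ$ has codimension $n+1$, we have $X\subset W^\circ$. So $X$ is a smooth projective variety of dimension $n$. The divisor $Y=X\times_PP_0$ is a general linear section of $W_0^\circ$; it is smooth, of dimension $n-1\ge3$. Theorem \ref{main} gives
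\[
\Pic(W^\circ)\xrightarrow{\ \sim\ }\Pic(X),\qquad\Pic(W_0^\circ)\xrightarrow{\ \sim\ }\Pic(Y).
\]
Assertions (i) and (ii) now follow from Lemma \ref{PicW}.

It remains to see that $X\to P$ is a closed immersion, so that $Y$ is a hyperplane section. As $X$ is proper, it suffices to show that $X$ contains no subscheme of length two of a fibre of $W^\circ\to P$. Let $d$ be the dimension of these fibres. Such subschemes form a family of dimension $2n+1+2d$. Containing a given one is a condition of codimension $2c=2n+2+2d$ on the $c$ hyperplanes. So a general $X$ contains none.
\end{proof}

\begin{remark}
Let $Y_i=(i+1)Y$. For large $i$ the map $\Pic(X)\to\Pic(Y_i)$ is bijective \cite[XII 4.9]{SGA2}. In our example $\Pic(Y_{m-1})\to\Pic(Y)$ is surjective and $\Pic(X)\to\Pic(Y)$ is not. Hence $\Pic(Y_{i+1})\to\Pic(Y_i)$ fails to be surjective for some $i\ge m-1$, where $m$ is as large as we wish. In his editorial note to \cite[XII 4.10]{SGA2}, Laszlo records that he knew no example of this kind.
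\end{remark}

\section{Open questions}

\begin{para}
We have proved Corollary \ref{logLef} for $j\ge2$, and the assertions of Theorem \ref{brauer} on $H^2$ and $\Br$, only for the geometric generic section. Do they hold on a dense open set of hyperplanes? The argument of Proposition \ref{general} does not apply to $H^2(X,\mu_p)$, which may be infinite.
\end{para}

\begin{para}
Corollary \ref{logLef} concerns the sections of $\Omega^j_{\log}$. One may ask for the same comparison for the Zariski cohomology groups $H^i(X,\Omega^j_{\log})$, in the range $i+j<\dim Y$. The case $i=j$ would be a Lefschetz theorem for Chow groups modulo $p$. For $i=j=1$ our proof of surjectivity passes through $\ell$-adic cohomology and the finite generation of the N\'eron--Severi group. We have no substitute for this step when $i=j\ge2$.
\end{para}

\end{document}
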